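\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\m}{\mathfrak m}
\newcommand{\rbar}{\bar r}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\tp}{^{\mathrm{top}}}
\newcommand{\Wex}{W^{\mathrm{expl}}}
\newcommand{\Wcr}{W^{\mathrm{cris}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\ch}{ch}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\begin{document}
\title{Unipotent homology and companion forms for unitary groups}
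\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rbar$ be an ordinary mod $p$ Galois representation coming from a definite unitary group of any rank, with $p$ totally split. We show that $\rbar$ is modular of a given Serre weight whenever suitable constituents occur in the homology of that weight for unipotent subgroups of $\GL_n(\Z_p)$. The criterion applies to all weights and involves no genericity condition on inertia. In rank at most four, when $\rbar$ is locally a sum of characters with non-trivial, non-cyclotomic ratios, we deduce the Serre weight conjecture of Bhatt, Gee and Kisin under Taylor--Wiles hypotheses.
\end{abstract}
\maketitle

\section{Introduction}

In rank greater than two, explicit forms of the weight part of Serre's conjecture have mostly been proved for generic Galois representations. Emerton, Gee and Herzig \cite{EGH} treated locally irreducible representations on $\mathrm U(3)$ by weight cycling. Le, Le Hung, Levin and Morra \cite{LLLM} proved Herzig's conjecture \cite{He09} in every rank, under Taylor--Wiles hypotheses and an inexplicit genericity condition. Without genericity, the ordinary weights are supplied by the work of Gee and Geraghty \cite{GG}, and in rank three Bartlett, Le Hung and Levin \cite{BLL} prove the conjecture in its Breuil--M\'ezard form. Recently Bhatt, Gee and Kisin \cite{BGK}, refining \cite{GHS}, proposed an explicit set of weights for every semisimple local representation, and showed that no other weights occur.

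The remaining problem is to produce the predicted weights. An automorphy lifting theorem only shows that some Jordan--H\"older factor of a characteristic zero weight is modular, and the local models used in \cite{LLLM} to separate these factors require genericity. We give here a different method, which applies to ordinary representations and treats each weight individually.

To state the results, let $p\ge5$, and let $F$ be a CM field in which $p$ splits completely, with totally real subfield $F^+\ne\Q$. Consider a definite unitary group of rank $n$ over $F^+$ which splits over $F$, and fix a sufficiently small tame level. Let $\rbar:G_F\to\GL_n(\F)$ be absolutely irreducible, with restrictions $\rhobar_v$ at the places $v|p$ of $F^+$. Let $S$ be the space of mod $p$ automorphic forms of this tame level and infinite level at $p$, localised at $\rbar$. We write $W(\rbar)$ for the set of Serre weights $\otimes_v\sigma_v$ which embed in $S$. (Normalisations are fixed in Subsections~\ref{notation} and~\ref{forms}.)

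We call $\rbar$ \emph{ordinary} if each $\rhobar_v$ is upper triangular, say with diagonal characters $\chi_{v,1},\dots,\chi_{v,n}$, and $S$ contains the principal series
\[\bigotimes_{v|p}\Ind_{B_-}^{\GL_n(\Q_p)}\bigl(\chi_{v,1}\omega^{1-n}\otimes\chi_{v,2}\omega^{2-n}\otimes\dots\otimes\chi_{v,n}\bigr).\]
This is so if $\rbar$ comes from an ordinary eigenform of the given tame level. We write $\chi_{v,i}=\omega^{a_{v,i}}$ on inertia, and assume throughout that
\begin{equation*}\tag{$*$}
\chi_{v,i}\chi_{v,j}^{-1}\ne1,\omega^{\pm1}\qquad(i\ne j).
\end{equation*}
This is a condition on characters of the whole decomposition group, and places no restriction on the $a_{v,i}$. Let $\bar U_0\subset\GL_n(\Z_p)$ be the group of lower triangular unipotent matrices.

\begin{ithm}\label{A}
Suppose that $\rbar$ is ordinary and that each $\rhobar_v$ is a sum of characters. Suppose that for each $v$, and some ordering of the $a_{v,i}$, the character $\bigotimes_i\omega^{a_{v,i}-n+i}$ of the diagonal torus occurs in $H_\bullet(\bar U_0,\sigma_v)$. Then $\otimes_v\sigma_v\in W(\rbar)$.
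\end{ithm}

Homology in degree zero gives the ordinary weights, and the shadow weights come from higher degrees. Nothing is assumed about the image of $\rbar$ beyond absolute irreducibility, and the tame level does not change.

Under Taylor--Wiles hypotheses there is a stronger, recursive criterion, which also allows wild ramification. Let $\bar N_0\cong\Z_p^{n-1}$ be the first column of $\bar U_0$. For a weight $\sigma$ of $\GL_n$, let $\partial_a(\sigma)$ be the set of weights $\tau$ of $\GL_{n-1}$ such that $\omega^{a-n+1}\otimes\tau$ is a Jordan--H\"older factor of $H_\bullet(\bar N_0,\sigma)$.

\begin{ithm}\label{B}
Suppose that $\rbar$ is ordinary and satisfies the hypotheses \textup{(TW)} of Subsection~\ref{forms}. Suppose that for each $v$ there is an $m\le n-1$ such that $\chi_{v,1},\dots,\chi_{v,m}$ are direct summands of $\rhobar_v$, and that there are weights
\[\tau_0=\sigma_v,\qquad\tau_l\in\partial_{a_{v,l}}(\tau_{l-1})\quad(1\le l\le m),\]
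with $\tau_m$ of highest weight congruent to $(a_{v,i}-n+i)_{i>m}$ modulo $p-1$. Then $\otimes_v\sigma_v\in W(\rbar)$.
\end{ithm}

Characters which are direct summands can always be moved to the front, in any order, without losing ordinarity (Lemma~\ref{wall}).

These criteria find every weight in the following two situations. We write $\Wcr$ for the set of weights defined by crystalline lifts and $\Wex$ for the explicit set of \cite{BGK}; see Subsection~\ref{explicit}.

\begin{ithm}\label{C}
Suppose that $\rbar$ is ordinary and that each $\rhobar_v$ is a sum of characters. Suppose that one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $n\le4$, and \textup{(TW)} holds.
\item Lusztig's character formula holds for restricted weights of $\GL_n$ in characteristic $p$, and $a_{v,i}-a_{v,j}\not\equiv k\pmod{p-1}$ for all $v$, all $i\ne j$ and all $|k|\le n-1$.
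\end{enumerate}
Then $\Wcr(\rhobar_v)=\Wex(\rhobar_v)$ for all $v$, and $W(\rbar)=\{\otimes_v\sigma_v:\sigma_v\in\Wex(\rhobar_v)\}$.
\end{ithm}

Part (i) includes all weights lying on alcove walls, and all coincidences among the $a_{v,i}$. The first hypothesis in (ii) holds when $p$ is large in terms of $n$ (see \cite{AJS}).

The idea of the proof is as follows. The homology in Theorem~\ref{A} detects higher extensions of $\sigma_v$ by a principal series. Such an extension forces $\sigma_v$ to be modular if the principal series splits off from a complex built out of $S$. (That it should split off from the Hecke eigenspace is predicted in \cite{BHHMS}.) We construct a substitute for such a splitting, in the form of a map from the ordinary part of $S$ for a parabolic subgroup to the ordinary part for the opposite one.

To see that this map is not zero, we join the two parabolics by a gallery of Borel subgroups. Each wall of the gallery carries an extension between principal series, of the kind studied in \cite{BE,BH,Hau}. Pa\v sk\=unas' description of the blocks of $\GL_2(\Q_p)$ matches this extension with one off-diagonal entry of the Galois representation over the Hecke algebra. The Yoneda product of the extensions then becomes a top class in a Koszul complex, and this class does not vanish. Related phenomena have been seen before: unipotent cohomology lies behind the weights attached to reducible representations in \cite{AS}, and Kozio\l{} \cite{Koz} found supersingular Hecke modules in the first pro-$p$ Iwahori cohomology of principal series.

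Our results fall short of the full conjecture of \cite{BGK}. The method needs a principal series to start from, so it says nothing when $\rhobar_v$ has an irreducible constituent of dimension greater than one. It uses $(*)$ and the splitting of $p$ in the rank one step. Finally, for $n\ge5$ we do not know whether the recursion of Theorem~\ref{B} always exhausts $\Wex$. This last question concerns only the representation theory of $\GL_n(\Z_p)$.

\subsection{The organisation of the paper}
Section~\ref{rep} contains the facts that we need about ordinary parts and about $\GL_2(\Q_p)$. In Section~\ref{axioms} we follow \cite{EGH} in isolating axioms in characteristics $p$ and zero, and deduce the former from the latter. Section~\ref{walls} contains the main argument, and proves axiomatic versions of Theorems~\ref{A} and~\ref{B}. In Section~\ref{calc} we compare the resulting criteria with $\Wex$. The theorems for unitary groups are deduced in Section~\ref{global}.

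\subsection{Notation and terminology}\label{notation}
Let $E/\Q_p$ be a sufficiently large finite extension, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $\F$. The cyclotomic character is $\varepsilon$ and its reduction is $\omega$. We normalise class field theory so that $\varepsilon(x)=x|x|$. We give $\varepsilon$ Hodge--Tate weight $1$, which is opposite to the convention of \cite{EGH,BGK}.

Put $G=\GL_n(\Q_p)$ and $K=\GL_n(\Z_p)$, and write $H_0=H\cap K$ for a subgroup $H$. The diagonal torus is $T$, and $B_+$, $B_-$ are the upper and lower triangular subgroups. Every parabolic subgroup $P=LN$ is understood to have $T\subset L$, and $\bar P=L\bar N$ is its opposite. Let $\eta_P$ be the algebraic character of $L$ whose $i$th entry is the number of roots of $N$ of the form $e_i-e_j$. Thus $\eta:=\eta_{B_+}=(n-1,\dots,0)$.

A \emph{weight} is an irreducible $\F$-representation of $\GL_n(\F_p)$. For dominant $\lambda$, let $V_\lambda$ be the Weyl module over $\cO$. For strictly decreasing $\nu\in\Z^n$, let $L[\nu]$ be the simple algebraic module over $\F$ of highest weight $\nu-\eta$. We call $\nu$ \emph{restricted} if $\nu_i-\nu_{i+1}\le p$ for all $i$. In that case $L[\nu]$ defines a weight $F[\nu]$, and every weight is of this form. Pontryagin duals are denoted by~$^\vee$.

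\section{Representation theory}\label{rep}
This section is preliminary. We recall ordinary parts and their top derived functor in Subsection~\ref{ord}, compare them with $K$-types in Subsection~\ref{ktypes}, and describe a block of $\GL_2(\Q_p)$ in Subsection~\ref{block}.

\subsection{Ordinary parts}\label{ord}
Let $A$ be a complete noetherian local $\cO$-algebra with residue field $\F$. Smooth and admissible $A[G]$-modules are as in \cite{Em1}; in particular each vector is killed by a power of $\m_A$. The functor $\Ord_P$ preserves admissibility, is transitive, is right adjoint to $\Ind_{\bar P}^G$ on locally admissible modules, and satisfies $\Ord_P\Ind_{\bar P}^G=\mathrm{id}$. For admissible $\Pi$ it is an $A[L_0]$-direct summand of $\Pi^{N_0}$. Hence it takes $K$-injective modules to $L_0$-injective ones. We put
\[I_P(U)=\Ind_{\bar P}^G(U\otimes\varepsilon^{-\eta_P}).\]

Let $L^-$ be the monoid of $l\in L$ with $l\bar N_0l^{-1}\subset\bar N_0$. For any smooth $\F[G]$-module $V$, it acts on $V^{\bar N_0}$ by Hecke operators, and we set
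\[J_P(V)=\bigl(\F[L]\otimes_{\F[L^-]}V^{\bar N_0}\bigr)\otimes\omega^{\eta_{\bar P}}.\]
The tensor product is a localisation, so $R^iJ_P(V)$ is obtained in the same way from $H^i(\bar N_0,V)$. In particular $K$-injective modules are acyclic. If $V$ is locally admissible then $J_P(V)=\Ord_{\bar P}V\otimes\omega^{\eta_{\bar P}}$.

Let $k=\dim N$. Poincar\'e duality identifies $H^{k-i}(\bar N_0,-)\otimes\omega^{\eta_{\bar P}}$ with $H_i(\bar N_0,-)\otimes\omega^{\eta_P}$, and gives $R^kJ_P(V)=V_{\bar N}\otimes\omega^{\eta_P}$ \cite[\S\S3.5--3.6]{Em2}. Evaluation at $1$ identifies $(\Ind_{\bar P}^GU)_{\bar N}$ with $U$ \cite{Vig}. So for locally admissible $U$ we have
\begin{equation}\label{JI}
J_P(I_{\bar P}U)=U,\qquad R^kJ_P(I_PU)=U.
\end{equation}

\subsection{Comparison with $K$-types}\label{ktypes}
Suppose that $P\supset B_+$. Call a dominant $\lambda$ \emph{$P$-regular} if $\lambda_i>\lambda_j$ for all roots $e_i-e_j$ of $N$. Let $V$ be either $V_\lambda$ or $L[\lambda+\eta]$, and let $V\tp$ be the sum of the weight spaces on which the centre of $L$ acts through $\lambda$. The following is a standard piece of Hida theory.

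\begin{lem}\label{control}
If $\lambda$ is $P$-regular and $\Pi$ is an admissible $A[G]$-module, then restriction followed by ordinary projection is a split surjection of $A$-modules
\[\Hom_K(V,\Pi)\to\Hom_{L_0}(V\tp,\Ord_P\Pi).\]
\end{lem}
\begin{proof}
Let $\cI\subset K$ be the preimage of $P(\F_p)$. Let $z$ be a central element of $L$ with $|\alpha(z)|<1$ for all roots $\alpha$ of $N$. The operator $\zeta=\lambda(z)z^{-1}$ preserves $V_\lambda$, and modulo $\varpi$ it is the projection onto $V\tp$. So it acts on $V$ in both cases.

Put $z*f=z\circ f\circ\zeta$, and let $U$ be the resulting Hecke operator on $\Hom_\cI(V,\Pi)$. It lowers the level along $\bar N$, and $\zeta$ is topologically nilpotent on $V/V\tp$. Hence, as usual, restriction identifies the $U$-ordinary part of $\Hom_\cI(V,\Pi)$ with the target in the lemma.

For $f$ in this ordinary part, define
\[f'=\sum_{g\in K/(K\cap zKz^{-1})}g\circ(z*f)\circ g^{-1}\in\Hom_K(V,\Pi).\]
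By $P$-regularity, $\zeta g^{-1}V\tp\subset\varpi V$ unless $g$ reduces into $N\bar P$. Thus if $\varpi f=0$, the maps $f'$ and $Uf$ agree on $V\tp$. The composite of $f\mapsto f'$ with the map in the lemma is therefore an endomorphism of an artinian $A$-module which is injective on $\varpi$-torsion. So it is bijective.
\end{proof}

\subsection{The generic reducible block of $\GL_2(\Q_p)$}\label{block}
Fix $\F$-valued characters $\chi_1,\dots,\chi_n$ of $\Q_p^\times$ satisfying $(*)$, and let $\chi=\otimes_i\chi_i$. Let $\cT$ be the category of locally finite smooth $\F[T]$-modules all of whose constituents are $\chi$. Equivalently, it is the category of discrete torsion modules over the mod $\varpi$ deformation ring of $\chi$.

Suppose that $\rho$ is crystalline with Hodge--Tate weights $\lambda+\eta$, and that its Weil--Deligne representation has semisimplification $\oplus_i\xi_i$. We write $\theta(\rho)$ for the character by which the spherical Hecke algebra acts on the $K$-fixed vectors of the smooth induction $\Ind_{B_-}^G(\otimes_i\xi_i|\cdot|^{i-n})$.

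Now let $n=2$, and write $I_1=I_{B_+}$ and $I_2=I_{B_-}$. Let $\mathfrak B$ be the category of locally finite smooth $\cO[G]$-modules with constituents among $I_1(\chi)$ and $I_2(\chi)$. Let $Z$ be the pseudodeformation ring of $\chi_1+\chi_2$.

\begin{thm}[Pa\v sk\=unas]\label{pask}
The category $\mathfrak B$ is a direct factor of the category of locally admissible modules, and its centre is $Z$. The reducibility ideal of $Z$ has a generator $t$ such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The objects of $\mathfrak B$ killed by $\varpi$ are equivalent to quadruples $(N_1,N_2,\phi,\psi)$, where the $N_i$ are discrete torsion $Z/\varpi$-modules, and $\phi:N_1\to N_2$ and $\psi:N_2\to N_1$ satisfy $\phi\psi=t$ and $\psi\phi=t$. For $U\in\cT$, the objects $I_1(U)$ and $I_2(U)$ correspond to $(U,0,0,0)$ and $(0,U,0,0)$.
\item Let $\rho$ be crystalline with weights $\lambda+\eta$ and semisimplified reduction $\chi_1\oplus\chi_2$. Let $h$ be a $K$-map from $V_\lambda$ to an admissible unitary Banach representation, on which the spherical Hecke algebra acts by $\theta(\rho)$. Then the closed subrepresentation generated by the image of $h$ belongs to the block $\mathfrak B$, and $Z$ acts on it through the trace of $\rho$.
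\end{enumerate}
\end{thm}

With a fixed central character, everything but (ii) is in \cite[Theorems 1.5 and 1.7, \S7.1, \S8, \S B.1]{Pa13}; see also \cite[\S3.4]{Pan}. As $p$ is odd, the central character can be freed by twisting by a square root of its universal deformation. For (ii), the subrepresentation is a quotient of a universal unitary completion. This completion is the Banach representation attached to $\rho$ if $\rho$ is irreducible \cite{BB,Pa09}, and is a continuous principal series otherwise \cite{BE}. The action of $Z$ on these is given in \cite{Pa13}.

\section{Abstract framework}\label{axioms}
We will apply our argument both to spaces of automorphic forms and to patched modules, so we list the properties that it uses. Those in characteristic $p$ appear in Subsection~\ref{modp}. In Subsection~\ref{char0} we derive them from local-global compatibility at crystalline points.

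\subsection{Axioms in characteristic $p$}\label{modp}
Fix elements $x_{ij}\in A$ for $i\ne j$, and write $x_\beta=x_{ij}$ when $\beta=e_i-e_j$. Let $\Pi$ be an admissible $A[G]$-module killed by $\varpi$.

Call $P$ \emph{slim} if $L$ has at most one block of size greater than one. For such $P$, let $O_P=O_P(\Pi)$ be the direct summand of $\Ord_P\Pi\otimes\varepsilon^{\eta_P}$ on which each block $\{i\}$ of size one acts with generalised eigencharacter $\chi_i$. Adjunction gives a map $\iota_P:I_P(O_P)\to\Pi$. If $B$ is a Borel subgroup then $O_B\in\cT$, and $O_B\ne0$ if and only if $\Pi$ contains $I_B(\chi)$. Here we use that $I_B(\chi)$ is irreducible, by $(*)$ and \cite{He11}.

\begin{enumerate}[label=A\arabic*]
\item \textsl{Injectivity.} $\Pi$ is injective as a smooth $\F[K]$-module.
\item \textsl{Triangularity.} If $P$ is slim and $\beta$ is not a root of $P$, then $x_\beta O_P=0$.
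\item \textsl{Reducibility.} If $P$ is slim with a block $\{i,j\}$ of size two, then $O_P$ lies in the block of $\GL_2(\Q_p)$ attached to $\chi_i+\chi_j$, and $t$ acts on it as $cx_{ij}x_{ji}$ for some $c\in A^\times$.
\end{enumerate}

These axioms pass to $K$-injective $A[G]$-submodules. Let $Q_l\supset B_+$ be the parabolic of type $(1,\dots,1,n-l)$, and let $\Gamma_l=(1+p\Z_p)^l$, embedded in the first $l$ coordinates of $T$. By transitivity of ordinary parts, the axioms also pass to the $\Gamma_l$-invariants of $O_{Q_l}$ and of $O_{\bar Q_l}$, regarded as representations of $\GL_{n-l}(\Q_p)$.

For Theorem~\ref{B} we need a further axiom, depending on an integer $m\le n-1$.
\begin{enumerate}[label=A\arabic*,start=4]
\item \textsl{Regularity.} We have $x_{ij}\in\m_A$ whenever $\min(i,j)\le m$. For $1\le l\le m$, the submodule $Y_l\subset O_{Q_l}$ killed by all $x_{ij}$ with $i\le l$ and $i<j$ is injective over $(\Z_p^\times)^l\times\GL_{n-l}(\Z_p)$.
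\end{enumerate}

\subsection{Axioms in characteristic zero}\label{char0}
Let $\rho:G_{\Q_p}\to\GL_n(A)$ be continuous, with $\rhobar^{\mathrm{ss}}=\oplus_i\chi_i$. Since the $\chi_i$ are distinct, we may lift idempotents and choose a basis so that
\[\rho(A[G_{\Q_p}])=\bigoplus_{i,j}\mathfrak a_{ij}E_{ij}.\]
Here the $E_{ij}$ are the elementary matrices, $E_{ii}$ corresponds to $\chi_i$, and the $\mathfrak a_{ij}$ are ideals with $\mathfrak a_{ii}=A$. For $i\ne j$, the space of $A$-linear maps from $\mathfrak a_{ij}/\sum_{l\ne i,j}\mathfrak a_{il}\mathfrak a_{lj}$ to $\F$ embeds in $\Ext^1(\chi_j,\chi_i)$ \cite[Theorem 1.5.5]{BC}, which is a line by $(*)$. So we can choose $x_{ij}$ with
\begin{equation}\label{gens}
\mathfrak a_{ij}=(x_{ij})+\sum_{l\ne i,j}\mathfrak a_{il}\mathfrak a_{lj}.
\end{equation}
If $\chi_i$ is a direct summand of $\rhobar$, then $x_{ij},x_{ji}\in\m_A$ for all $j\ne i$.

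Let $\tilde\Pi$ be an admissible $A[G]$-module, and put $M(V)=\Hom_K(V,\tilde\Pi)^\vee$. Let $\Pi\subset\tilde\Pi[\varpi]$ be an $A[G]$-submodule satisfying A1.

\begin{enumerate}[label=\~A\arabic*]
\item \textsl{Injectivity.} $\tilde\Pi$ is injective as a smooth $\cO[K]$-module.
\item \textsl{Crystalline points.} For every dominant $\lambda$, the module $M(V_\lambda)$ embeds in the product of its fibres at the closed points $y$ of $\operatorname{Spec}A[1/p]$. If the fibre at $y$ is non-zero, then $\rho_y$ is crystalline with weights $\lambda+\eta$, and the spherical Hecke algebra acts on the fibre by $\theta(\rho_y)$.
\item \textsl{Depth.} We have $A=A'\widehat\otimes_\cO R^\square_{\rhobar}$, with $\rho$ conjugate to the universal lift. For every weight $\sigma$, the module $\Hom_K(\sigma,\Pi)^\vee$ is zero or Cohen--Macaulay of dimension $d:=\dim A'/\varpi+n^2+\binom n2$.
\end{enumerate}

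The first half of the next proof is a density argument going back to Emerton; compare \cite{BD} and \cite[\S3.5]{Pan}.

\begin{prop}\label{implies}
Axioms \textup{\~A1} and \textup{\~A2} imply \textup{A2} and \textup{A3}. If moreover \textup{\~A3} holds and $\chi_1,\dots,\chi_m$ are direct summands of $\rhobar$, then \textup{A4} holds.
\end{prop}
\begin{proof}
After permuting the indices we may assume that $P\supset B_+$. Define $\tilde O_P\subset\Ord_P\tilde\Pi\otimes\varepsilon^{\eta_P}$ in the same way as $O_P$, so that $O_P\subset\tilde O_P$. For $P$-regular $\lambda$ put
\[M_P(\lambda)=\Hom_{L_0}(V_\lambda\tp\otimes\varepsilon^{\eta_P},\tilde O_P)^\vee.\]
This is a direct summand of $M(V_\lambda)$, by Lemma~\ref{control}.

The matrix coefficients of the $V_\lambda\tp$ span a dense subspace of the continuous functions on $L_0$. Indeed polynomial functions are dense, and twisting by the $(p-1)p^r$th power of $\eta_P$ makes any highest weight for $L$ dominant and $P$-regular as $r\to\infty$. By \~A1, the dual of $\tilde O_P$ is projective over $\cO[[L_0]]$. With \~A2, it follows that an $A[L]$-endomorphism of $\tilde O_P$ is zero as soon as it is zero on every fibre of every $M_P(\lambda)$.

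Consider a non-zero fibre, at a point $y$. By Lemma~\ref{control}, its dual consists of ordinary projections of spherical vectors with eigencharacter $\theta(\rho_y)$. Hence each eigencharacter of the spherical Hecke algebra of $L$ on it comes from a distribution of the Frobenius eigenvalues of $\rho_y$ among the blocks of $L$. Ordinarity says that in each block the total slope matches the sum of the corresponding entries of $\lambda+\eta$.

By weak admissibility, $\rho_y$ therefore has a filtration whose graded pieces are crystalline, with these eigenvalues and weights. The piece with the largest weights is a subrepresentation. Slopes in different blocks are different, so the distribution is unique. For the same reason the Hecke algebra of $L$ is unramified over that of $G$ at this point. So it acts on the fibre by scalars, namely by the characters $\theta$ of the graded pieces.

By the definition of $\tilde O_P$, the piece belonging to a block $\{i\}$ reduces to $\chi_i$. The filtration is stable under all the $E_{ii}$, so it is the standard one, and $\rho_y$ is valued in $P$. Hence $\mathfrak a_{ij}$ kills $\tilde O_P$ whenever $e_i-e_j$ is not a root of $P$. This gives A2.

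Suppose that $\{i,j\}$ is a block, and let $\bar A$ be the image of $A$ in the endomorphisms of $\tilde O_P$. The corresponding $2\times2$ block of $\rho$ is now a representation over $\bar A$, and its trace defines a map $Z\to\bar A$. By Theorem~\ref{pask}(ii), the projector away from $\mathfrak B$ vanishes on all fibres, and so does the difference between the two actions of any element of $Z$. So both vanish on $\tilde O_P$. Finally $t\bar A=\mathfrak a_{ij}\mathfrak a_{ji}\bar A=x_{ij}x_{ji}\bar A$, because the products in \eqref{gens} vanish in $\bar A$. This gives A3.

For A4, let $P=Q_l$ with $l\le m$. For an $\F[L_0]$-module $\tau$ of finite length put $D(\tau)=\Hom_{L_0}(\tau\otimes\omega^{\eta_P},O_P)^\vee$; this is an exact functor. If $\tau$ is irreducible, then $\tau=F[\lambda+\eta]\tp$ for a $P$-regular $\lambda$ with $\lambda+\eta$ restricted. By Lemma~\ref{control} and \~A3, the module $D(\tau)$ is zero or Cohen--Macaulay of dimension $d$. It is also a quotient of $M_P(\lambda)$. So modulo its annihilator, $\rho$ is valued in $P$ and its diagonal blocks factor through crystalline lifting rings of fixed regular weights.

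Divide further by the $x_\beta$, for $\beta$ a root of $N$. Then $\rho$ becomes block diagonal, by \eqref{gens} and Nakayama's lemma. The special fibre of a regular crystalline lifting ring in rank $r$ has dimension $r^2+\binom r2$ \cite{Kis}. Thus if the blocks have sizes $r_b$, our quotient of $A$ has dimension at most
\[\dim A'/\varpi+\sum_b\Bigl(r_b^2+\binom{r_b}2\Bigr)+2\dim N=d-\dim N,\]
where the term $2\dim N$ accounts for the choice of decomposition into blocks. The $x_\beta$ therefore form a regular sequence on $D(\tau)$, for irreducible $\tau$ and hence for all $\tau$. It follows that $\tau\mapsto D(\tau)/\sum_\beta x_\beta D(\tau)$ is exact, which says that $Y_l$ is injective.
\end{proof}

\section{From a parabolic to its opposite}\label{walls}
In Subsection~\ref{onewall} we compare the ordinary parts for two adjacent Borel subgroups. In Subsection~\ref{opposite} we iterate this along a gallery, and in Subsection~\ref{main} we deduce the existence of weights.

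\subsection{Crossing one wall}\label{onewall}
Suppose that $\Pi$ satisfies A1--A3. Let $\beta=e_i-e_j$ be a simple root of a Borel subgroup $B$. Let $B'$ be the reflection of $B$ in $\beta$, and let $P$ be the parabolic generated by $B$ and $B'$.

\begin{lem}\label{wall}
There are an $A$-linear exact sequence in $\cT$ and an exact sequence of exact functors on $\cT$,
\[\vartheta:\ 0\to O_{B'}\to X\to O_B\to0,\qquad\epsilon:\ 0\to I_B\to\mathcal E\to I_{B'}\to0,\]
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The kernel of $x_\beta$ on $X$ is exactly $O_{B'}$.
\item If $\gamma$ is not a root of $P$, then $x_\gamma X=0$.
\item In $\Ext^1_{A[G]}(I_{B'}O_B,\Pi)$ we have $\iota_B\circ\epsilon(O_B)=-\iota_{B'}\circ I_{B'}(\vartheta)$.
\end{enumerate}
In particular, if $x_\beta\in\m_A$ and $O_B\ne0$, then $O_{B'}\ne0$.
\end{lem}
\begin{proof}
By A3, the module $O_P$ corresponds to a quadruple $(N_1,N_2,\phi,\psi)$, with commuting actions of $A$ and of the remaining factors of $L$. By adjunction, $O_B=\ker\phi$ and $O_{B'}=\ker\psi$.

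The maps $\phi$ and $\psi$ are surjective. Otherwise $O_P$ would have a non-zero parabolically induced quotient, and hence non-zero coinvariants for a unipotent subgroup $\Z_p$. This is impossible, as $O_P$ is injective over $\GL_2(\Z_p)$. In particular $t$ is surjective on $N_1$.

By A2, the element $x_{ji}$ kills $\ker\phi$ and $x_{ij}$ kills $\ker\psi$. So there are maps $g:N_2\to N_1$ and $h:N_1\to N_2$ with $x_{ji}=g\phi$ on $N_1$ and $x_{ij}=h\psi$ on $N_2$. On $N_1$ we find
\[ght=gh\psi\phi=x_{ij}g\phi=x_{ij}x_{ji}=c^{-1}t.\]
Hence $gh=c^{-1}$. Thus $h$ is injective, and the kernel of $x_{ij}$ on $N_2$ is $\ker\psi$.

Let $X$ be the kernel of $t$ on $N_2$. Then $\psi$ maps $X$ onto $\ker\phi$. This defines $\vartheta$, and we have just proved (i). Property (ii) follows from A2 for $P$.

Define $\mathcal E(U)$ by applying $I_P$ to the quadruple $(U,U,0,\mathrm{id})$. Applying $I_P$ to the subobject $(\ker\phi,X,0,\psi)$ of $O_P$ gives an extension of $I_{B'}O_B$ by $I_BO_B\oplus I_{B'}O_{B'}$, with class $(\epsilon(O_B),I_{B'}(\vartheta))$. The map $\iota_P$ extends $\iota_B+\iota_{B'}$ to this extension, which proves (iii). The last assertion follows from (i), since $x_\beta$ is then locally nilpotent on $X$.
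\end{proof}

\subsection{The comparison map}\label{opposite}
Let $f:\Pi\to\Pi'$ be an $A[G]$-linear map between modules satisfying A1--A3. We call $f$ \emph{good} if it is injective on $O_B(\Pi)$ for every Borel subgroup $B$. Working with maps rather than modules is what will allow us to iterate.

Let $P=LN$ be slim, let $k=\dim N$, and let $x_1,\dots,x_k$ be the elements $x_\beta$ for the roots $\beta$ of $N$. Let $Y\subset O_P(\Pi)$ be the submodule killed by all of them. For an $A$-module $V$, let $C(V)$ be the Koszul complex $V\otimes\bigwedge^\bullet\langle y_1,\dots,y_k\rangle$, in degrees $0$ to $k$, with differential $\sum_lx_l\,y_l\wedge$. We have maps of complexes
\begin{equation}\label{maps}
I_P(Y)\xrightarrow{\iota_P}C(\Pi)\xrightarrow{f}C(\Pi').
\end{equation}
By A1, $RJ_P(C(\Pi'))=C(J_P\Pi')$. This has $C(O_{\bar P}(\Pi'))$ as a direct summand, and the differential of the summand is zero by A2. Applying $R^kJ_P$ to \eqref{maps} and using \eqref{JI}, we obtain an $A[L]$-linear map
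\[u:Y\to O_{\bar P}(\Pi').\]
Reordering the $x_l$ changes $u$ only by a sign.

For a weight $\sigma$, write $\mathcal H_i(\sigma)=H_i(\bar N_0,\sigma)\otimes\omega^{\eta_P}$. Shapiro's lemma and the Hochschild--Serre spectral sequence give
\begin{equation}\label{HS}
\Ext^j_{L_0}(\mathcal H_i(\sigma),Y)\Rightarrow\Ext_K^{i+j}(\sigma,I_PY).
\end{equation}

\begin{prop}\label{comparison}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $f$ is good, then for every Borel subgroup $B\subset P$, the map $u$ is injective on $O_{B\cap L}(Y)$.
\item Suppose that $f$ induces the zero map on $\Hom_K(\sigma,-)$. Then $u\circ g=0$ for every $g\in\Hom_{L_0}(\mathcal H_i(\sigma),Y)$ in the image of the edge map of \eqref{HS}.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with (ii). Let $\varphi\in\Ext^i_K(\sigma,I_PY)$ have edge image $g$. By A1, we have $R\!\Hom_K(\sigma,C(\Pi))=C(\Hom_K(\sigma,\Pi))$, and likewise for $\Pi'$. So the composite of $\varphi$ with \eqref{maps} is zero in the derived category of $K$. Taking $\bar N_0$-cohomology, we see that
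\[H^{k-i}(\bar N_0,\sigma)\otimes\omega^{\eta_{\bar P}}\xrightarrow{\varphi}H^k(\bar N_0,I_PY)\otimes\omega^{\eta_{\bar P}}\to Y\xrightarrow{u}O_{\bar P}(\Pi')\]
is zero. The second arrow is induced by evaluation at $1$. So under Poincar\'e duality the composite of the first two is $\pm g$, as required.

We prove (i) in three steps. The module $O_{B\cap L}(Y)$ is the part of $O_B(\Pi)$ killed by $x_1,\dots,x_k$. Let $v$ be a non-zero $T$-map from $\chi$ to this module. Write $I^L$ for the functor $I_{B\cap L}$ of the group $L$, and let $v^\sharp:I^L(\chi)\to Y$ be adjoint to $v$. It suffices to show that $u\circ v^\sharp\ne0$.

\emph{Step 1: a chain of classes.} Choose a minimal gallery of Borel subgroups from $B^0=B$ to $B^k=(B\cap L)\bar N$. It crosses the wall of each root of $N$ once, and no others. Number the roots $\beta_1,\dots,\beta_k$ and the elements $x_l$ in this order. Write $O_l$, $I_l$, $\iota_l$ for the objects attached to $B^l$. Let $\vartheta_l$, $X_l$, $\epsilon_l$ be given by Lemma~\ref{wall} for the pair $(B^{l-1},B^l)$.

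In the derived category of $\cT$, the map $v$ defines $c_0:\chi\to C(O_0)$. Since $\vartheta_l$ is $A$-linear, it has a connecting map $C(O_{l-1})\to C(O_l)[1]$. Composing these gives maps $c_l:\chi\to C(O_l)[l]$. Lemma~\ref{wall}(iii) and the naturality of $\epsilon_l$ show that
\[\iota_l\circ I_l(c_l)=\pm\,\iota_{l-1}\circ I_{l-1}(c_{l-1})\circ\epsilon_l(\chi).\]
Hence, as maps $I_k(\chi)\to C(\Pi)[k]$,
\begin{equation}\label{product}
\iota_k\circ I_k(c_k)=\pm\,\iota_0\circ I_0(c_0)\circ\epsilon_1(\chi)\circ\dots\circ\epsilon_k(\chi).
\end{equation}

\emph{Step 2: the last class is not zero.} We claim that the class of $c_l$ in $H^l(C(O_l))$ is represented by a cocycle in which the coefficient $v_l$ of $y_1\wedge\dots\wedge y_l$ is non-zero. This holds for $l=0$.

Given such a cocycle for $l-1$, lift it to $C(X_l)$ and apply the differential. The roots $\beta_1,\dots,\beta_{l-1}$ are not roots of the parabolic generated by $B^{l-1}$ and $B^l$. So $x_1,\dots,x_{l-1}$ kill $X_l$, by Lemma~\ref{wall}(ii). Thus $v_l=\pm x_l\tilde v_{l-1}$, where $\tilde v_{l-1}\in X_l$ lifts $v_{l-1}$. This is non-zero by Lemma~\ref{wall}(i), proving the claim. As all the $x_l$ kill $O_k$, the class of $c_k$ in $H^k(C(O_k))=O_k$ is $v_k\ne0$.

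\emph{Step 3: conclusion.} We have $I_0=I_P\circ I^L$ and $I_k=I_{\bar P}\circ I^L$. Compose \eqref{product} with $f$, apply $RJ_P$, take $H^0$, and project to $O_{\bar P}(\Pi')$. By \eqref{JI}, each side gives a map $I^L(\chi)\to O_{\bar P}(\Pi')$.

On the right, this map factors through $R^kJ_P(I_0\chi)=I^L(\chi)$, and the second factor is $u\circ v^\sharp$ by the definition of $u$. On the left, we use the natural transformation $I^L=J_PI_k\to RJ_PI_k$ on complexes in $\cT$. It identifies the map with the adjoint of $f(v_k):\chi\to O_{B^k}(\Pi')$. This is non-zero by Step~2, since $f$ is good. Hence $u\circ v^\sharp\ne0$.
\end{proof}

\subsection{The main theorem}\label{main}
Write $\chi_i=\omega^{a_i}$ on $\Z_p^\times$.

\begin{thm}\label{abstract}
Suppose that $\Pi$ satisfies \textup{A1--A3} and contains $I_{B_+}(\chi)$. Then $\Hom_K(\sigma,\Pi)\ne0$ for a weight $\sigma$ in each of the following cases.
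\begin{enumerate}[label=\textup{(\roman*)}]
\item All $x_{ij}$ lie in $\m_A$, and $\chi\omega^{-\eta}$ occurs in $H_\bullet(\bar U_0,\sigma)$.
\item Axiom \textup{A4} holds, and there are weights $\tau_0=\sigma$ and $\tau_l\in\partial_{a_l}(\tau_{l-1})$ for $1\le l\le m$, such that $\tau_m=F[\mu]$ with $\mu\equiv(a_{m+1},\dots,a_n)\pmod{p-1}$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that $\Hom_K(\sigma,\Pi)=0$.

(i) Apply Proposition~\ref{comparison} with $P=B_+$ and $f=\mathrm{id}$. Then $Y\ne0$, as the $x_{ij}$ are locally nilpotent, and $u$ is injective. Choose $i$ minimal such that $\chi$ occurs in $\mathcal H_i(\sigma)$. Since $T(\F_p)$ acts on $Y$ through $\chi$, the lower rows of \eqref{HS} vanish, and the edge map in degree $i$ is bijective. Its target contains a non-zero map $g$, and $u\circ g=0$ is a contradiction.

(ii) Put $\Pi_l=Y_l^{\Gamma_l}$ and $\Pi_l'=O_{\bar Q_l}^{\Gamma_l}$, with $\Pi_0=\Pi_0'=\Pi$. By A4 and the remarks preceding it, these satisfy A1--A3 for $\GL_{n-l}$. We construct good maps $f_l:\Pi_l\to\Pi_l'$ inducing zero on $\Hom(\tau_l,-)$, starting from $f_0=\mathrm{id}$.

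Apply Proposition~\ref{comparison} to $f_{l-1}$ and the upper triangular parabolic of type $(1,n-l)$. Here $Y=Y_l^{\Gamma_{l-1}}$, which is injective over $L_0$. Let $f_l$ be the map induced by $u$ on $\Gamma_l$-invariants. It is good by part (i) of the proposition.

A map $\tau_l\to\Pi_l$ is the same as an $L_0$-map $g_0:\omega^{a_l}\otimes\tau_l\to Y$. The source of $g_0$ is a subquotient of some $\mathcal H_i(\tau_{l-1})$. As $Y$ is injective, there is a map $g:\mathcal H_i(\tau_{l-1})\to Y$ whose image contains that of $g_0$. For the same reason \eqref{HS} degenerates, so $g$ lies in the image of the edge map. Hence $u\circ g=0$ by part (ii) of the proposition, and so $u\circ g_0=0$. This completes the construction.

Now $\Pi_m$ contains the principal series of $\GL_{n-m}(\Q_p)$ attached to $(\chi_{m+1},\dots,\chi_n)$, because $O_{B_+}(\Pi)$ has a $T$-eigenvector killed by $\m_A$. This principal series is irreducible and $f_m$ is good, so $f_m$ is injective on it. But it contains $\tau_m$, by Frobenius reciprocity. This is a contradiction.
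\end{proof}

\section{Calculations of unipotent homology}\label{calc}
We recall the predicted weights in Subsection~\ref{explicit}. We then show that they satisfy the criteria of Theorem~\ref{abstract}, for generic exponents in Subsection~\ref{generic} and for $n\le4$ in Subsection~\ref{small}.

\subsection{The predicted weights}\label{explicit}
Let $\preceq$ be the order on multisets of $n$ integers generated by the downward moves
\[\{x,y\}\longmapsto\{x-kp,\ y+kp\},\qquad0<kp<x-y.\]
On decreasing rearrangements this is the strong linkage order $\uparrow$, for the unshifted action of the $p$-dilated affine Weyl group (see \cite[II.6]{Jan} and \cite[Appendix A]{GHS}).

Let $\rhobar$ be a sum of characters with inertial exponents $a_i$. We define $\Wcr(\rhobar)$ to be the set of $F[\nu]$ such that $\rhobar$ has a crystalline lift with weights $\nu$. We define $\Wex(\rhobar)$ to be the set of $F[\nu]$ such that some $\mu\preceq\nu$ reduces to $\{a_1,\dots,a_n\}$ modulo $p-1$.

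\begin{thm}[Bhatt--Gee--Kisin]\label{elim}
We have $\Wcr(\rhobar)\subset\Wex(\rhobar)$.
\end{thm}
\begin{proof}
Suppose that there is a lift with weights $\nu$. Theorem 1.2 of \cite{BGK} gives $\mu\preceq\nu$ and a division of $\mu$ into cycles with the following property. On inertia, $\rhobar$ is the sum, over the cycles $(\mu_0,\dots,\mu_{r-1})$, of the conjugates of $\omega_r^{\sum\mu_ip^i}$, where $\omega_r$ is a fundamental character of niveau $r$.

If this character is $\omega^a$, then $\mu_i=a+p\xi_i-\xi_{i-1}$ for some integers $\xi_i$, with $i\in\Z/r$. Whenever two entries $a+p\zeta-\xi$ and $a+p\zeta'-\xi'$ have $\zeta>\zeta'$ and $\xi<\xi'$, exchanging $\zeta$ and $\zeta'$ is a downward move. After finitely many such moves the entries are $a+(p-1)\xi_i$, as required.
\end{proof}

The proof also shows that $\Wex(\rhobar)$ is the set defined in \cite{BGK}.

\subsection{Generic exponents}\label{generic}

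\begin{prop}\label{euler}
Assume the hypotheses of Theorem~\ref{C}\textup{(ii)} for $p$ and $a=(a_i)$. If $F[\nu]\in\Wex(\rhobar)$, then $\omega^{a-\eta}$ occurs in $H_\bullet(\bar U_0,F[\nu])$.
\end{prop}
\begin{proof}
Write $\ch L[\nu]\cdot\sum_w\operatorname{sgn}(w)e^{w\eta}=\sum_{\mu\in\Z^n}c_\mu e^\mu$. Filtering $\bar U_0$ by root subgroups, we see that the multiplicity of $\omega^{a-\eta}$ in the Euler characteristic of the homology is the sum of the $c_\mu$ with $\mu\equiv a\pmod{p-1}$. By strong linkage only those $\mu\preceq\nu$ contribute.

Let $\mu,\mu'\preceq\nu$ both be congruent to $a$. They have the same multiset of residues modulo $p$, and their entries lie in $[\nu_n,\nu_1]$. If $\mu_i-\mu_j'=kp$, then $|k|\le n-1$ and $a_i-a_j\equiv k\pmod{p-1}$. This forces $i=j$ and $k=0$. So there is exactly one such $\mu$, and its entries are distinct modulo $p$. By Lusztig's formula, $\pm c_\mu$ is the value at $1$ of the Kazhdan--Lusztig polynomial of a comparable pair. Hence it is not zero.
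\end{proof}

This Euler characteristic vanishes whenever two of the $a_i$ coincide, so the argument cannot reach all weights. The recursion does better.

\subsection{Rank at most four}\label{small}
Let $\Sigma(\sigma)$ be the set of multisets in $\Z/(p-1)$ admitting an ordering $(a_i)$ and a chain as in Theorem~\ref{abstract}(ii) with $m=n-1$. We say that a multiset of integers is \emph{reached} from $\sigma$ if its reduction lies in $\Sigma(\sigma)$. Poincar\'e duality for $\bar N_0$ shows that $\mu$ is reached from $F[\nu]$ if and only if $-\mu$ is reached from $F[-\nu_n,\dots,-\nu_1]$. We refer to this as duality.

For $\mu\in\Z^n$, let $[\mu]$ be the Weyl character of $\mu-\eta$; it is alternating in the entries of $\mu$. If $V$ is the standard representation and $V^{(1)}$ its Frobenius twist, then $[\mu]V^{(1)}=\sum_i[\mu+pe_i]$. On $\GL_n(\F_p)$ this has the same constituents as $\sum_i[\mu+e_i]$.

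Fix a restricted $\nu$. For $\ell\in\Z$, let $R_\ell$ be the virtual character of $\GL_{n-1}$ obtained from $\ch L[\nu]$ by the linear rule
\[[\mu]\longmapsto\sum_{i:\,\mu_i=\ell}(-1)^i[\mu_1,\dots,\widehat{\mu_i},\dots,\mu_n].\]

\begin{lem}\label{survive}
We have $F[\nu_2,\dots,\nu_n]\in\partial_{\nu_1}(F[\nu])$. Suppose that $n\le4$, that $\ell>\nu_n$ and that $\ell\ge\nu_1-p$. If a simple algebraic module has positive coefficient in $R_\ell$, then all of its $\GL_{n-1}(\F_p)$-constituents lie in $\partial_\ell(F[\nu])$.
\end{lem}
\begin{proof}
The first assertion comes from $H_0$. For the second, grade $L[\nu]$ by the action of the first factor $\GL_1$, with the highest weight in degree zero and $\bar{\mathfrak n}=\operatorname{Lie}\bar N$ in degree one. The graded ring of $\F[[\bar N_0]]$ is the symmetric algebra of $\bar{\mathfrak n}$. So there is an equivariant spectral sequence
\[H_i(\bar{\mathfrak n},L[\nu])_j\Rightarrow H_i(\bar N_0,L[\nu]),\]
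whose differentials lower $i$ by one and strictly raise the degree $j$. They commute with $\GL_1(\F_p)$, so they raise $j$ by at least $p-1$.

As $L[\nu]$ is simple over the Lie algebra, $H_0$ lies in degree zero. Also $H_2$ lies in degrees at least two. Hence the part of $H_1$ in degrees at most $p$ survives. By the Weyl character formula, $-R_\ell$ is the Euler characteristic in degree $\nu_1-\ell$. Finally, $H_3$ can only occur in degree $\nu_1-\nu_n$. So a module with positive coefficient in $R_\ell$ occurs in $H_1$, and survives.
\end{proof}

\begin{prop}\label{four}
If $n\le4$ and $\nu$ is restricted, then every $\mu\preceq\nu$ is reached from $F[\nu]$.
\end{prop}
\begin{proof}
We use induction on $n$, together with Lemma~\ref{survive}. If $\mu$ contains $\nu_1$, the first assertion of the lemma applies; by duality the same goes for $\nu_n$. So we consider only those $\mu$ containing neither, and there are none if $n\le2$. The character formulae below are those of \cite[II.8.20]{Jan}. They hold on the upper closures of the alcoves by \cite[II.7.17]{Jan}.

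\emph{Step 1: $n=3$.} Let $\nu=(a,b,c)$. We must have $a-c>p$ and $\mu=\{c+p,b,a-p\}$, and then $\ch L[\nu]=[a,b,c]-[c+p,b,a-p]$. By duality assume that $a-b\ge b-c$. Then $R_{a-p}=[c+p,b]$ if $a-b<p$, and $R_{a-p}=[c+p,b]+[b,c]V^{(1)}$ if $a-b=p$. So $\mu$ is reached through $F[c+p,b]$ if $b-c<p$, and through $F[b,c+1]$ otherwise.

From now on let $\nu=(a,b,c,d)$.

\emph{Step 2: $a-c\le p$, or dually $b-d\le p$.} In the first case the only possibility is $\mu=\{b,d+p,c,a-p\}$, with $a-d>p$. The highest term of $R_b$ is $[a,c,d]$, which is restricted, and $\{d+p,c,a-p\}\preceq(a,c,d)$. So $\mu$ is reached.

We may now assume that $a-c>p$ and $b-d>p$. Applying the moves, we find that the multisets to be reached are
\[\mu^1=\{c+p,a-p,d+p,b-p\},\qquad\mu^2=\{b,a-p,d+p,c\},\]
and, if $a-d>2p$,
\begin{gather*}
\mu^3=\{d+2p,b,c,a-2p\},\qquad\mu^4=\{d+2p,a-p,c,b-p\},\\
\mu^5=\{c+p,b,d+p,a-2p\}.
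\end{gather*}
Duality exchanges $\mu^4$ with $\mu^5$ and preserves the others.

\emph{Step 3: $a-d\le2p$.} Here
\begin{multline*}
\ch L[\nu]=[a,b,c,d]-[c+p,b,a-p,d]-[a,d+p,c,b-p]\\
+[c+p,d+p,a-p,b-p]-2[b,d+p,a-p,c].
\end{multline*}
By duality assume that $a-b\le c-d$, so that $a-b<p$. If $b\ne c+p$, then
\[R_{c+p}=\ch L[b,a-p,d],\qquad R_b=[a-p,c,d]V^{(1)}+[d+p,a-p,c].\]
If $b=c+p$, then $R_b$ is the sum of these two expressions. In either case $\mu^1$ is reached through $F[b,a-p,d]$. If $a-d<2p$, then $\mu^2$ is reached through $F[d+p,a-p,c]$. If $a-d=2p$, then $c-d\ge2$, and $\mu^2$ is reached through $F[a-p,c,d+1]$.

\emph{Step 4: $a-d>2p$, with $a-b<p$ and $c-d<p$.} Whenever $a-d>2p$ we have
\begin{multline*}
\ch L[\nu]=[a,b,c,d]-[c+p,b,a-p,d]-[a,d+p,c,b-p]\\
-[d+2p,b,c,a-2p]+[c+p,b,d+p,a-2p]+[d+2p,a-p,c,b-p]\\
-2[c+p,a-p,d+p,b-p]+3[b,a-p,d+p,c].
\end{multline*}
In the present case this gives
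\begin{align*}
R_{d+2p}&=\ch L[b,c,a-2p],\\
R_{a-p}&=[c,b-p,d]\wedge^2\!V^{(1)}+[d+p,c,b-p]V^{(1)}+[b,d+p,c].
\end{align*}
The first reaches $\mu^3$ and $\mu^4$, and hence $\mu^5$ by duality. The last term of the second reaches $\mu^2$. If $b-c=p$, then $\mu^1=\mu^2$. Otherwise $\mu^1$ is reached through the last term of
\[R_{c+p}=[b-p,a-2p,d]\wedge^2\!V^{(1)}+[a-p,d+p,b-p].\]

\emph{Step 5: $a-d>2p$, with $a-b=p$, or dually $c-d=p$.} Assume the former. Then $\mu^3=\mu^4$ and $\mu^5=\mu^1$, and every $\mu^i$ contains $b$. The formula of Step~4 becomes
\[\ch L[\nu]=[a,b,c,d]-[a,d+p,c,b-p]-[c+p,b,d+p,b-p].\]
Thus $R_b-[b,c,d]V^{(1)}$ equals $[c,b-p,d]\wedge^2\!V^{(1)}$ if $b-c<p$, and equals $[b,d+p,c]$ if $b-c=p$. Both are effective, so the constituents of $[b,c+1,d]$ and of $[b,c,d+1]$ lie in $\partial_b(F[\nu])$.

If $c-d<p$, then $b-c\ge2$, and $F[b,c+1,d]$ reaches $\mu^1$. If $c-d\ge2$, then $F[b,c,d+1]$ reaches $\mu^2$. It also reaches $\mu^3$: by one move if $b-d>p+1$, and because $\mu^3\equiv\mu^2$ modulo $p-1$ if $b-d=p+1$. Finally, if $c-d=p$ then $\mu^1=\mu^3$, and if $c-d=1$ then $b-c=p$ and all the $\mu^i$ are congruent modulo $p-1$. This covers every case.
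\end{proof}

For example, Step~5 shows that $\{2,2,1,1\}$ is reached from $F[2p+1,p+1,p,0]$, although the Euler characteristic of Subsection~\ref{generic} vanishes for these exponents.

\section{Global applications}\label{global}
It remains to check the axioms for unitary groups. We do this in Subsection~\ref{forms}, and prove the theorems of the introduction in Subsection~\ref{proofs}.

\subsection{Automorphic forms and patched modules}\label{forms}
We use the setting of \cite[\S7.1]{EGH}. For each $v|p$, choose a place of $F$ above $v$. This identifies the unitary group at $v$ with $G$, and defines $\rhobar_v$. Fix a sufficiently small tame level $U^p$. To an automorphic representation $\pi$ we attach $r_\pi\otimes\varepsilon^{n-1}$, where $r_\pi$ is as in \cite[Theorem 7.2.1]{EGH}. Let $\m$ be the maximal ideal of the Hecke algebra which corresponds to $\rbar$ in this normalisation, and put
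\[\tilde S=\varinjlim_{U_p}S(U^pU_p,E/\cO)_\m,\qquad S=\tilde S[\varpi].\]
Since $U^p$ is sufficiently small, $\tilde S$ is injective over $\prod_{v|p}K$. Since $\rbar$ is absolutely irreducible, it lifts to the completed Hecke algebra $\mathbb T_\m$, which is a quotient of a global deformation ring.

Fix $v$, and a weight $\sigma^v=\otimes_{v'\ne v}\sigma_{v'}$. Let $V^v$ be the tensor product of Weyl modules with quotient $\sigma^v$. Taking homomorphisms equivariant for $\prod_{v'\ne v}K$, put
\[\tilde\Pi=\Hom(V^v,\tilde S),\qquad\Pi=\Hom(\sigma^v,S).\]
With $A=\mathbb T_\m$, Axioms A1 and \~A1 hold. The module $M(V_\lambda)$ is $\cO$-flat, and $M(V_\lambda)[1/p]$ is the dual of a space of classical forms of level prime to $p$, on which $\mathbb T_\m$ acts semisimply. So \~A2 follows from local-global compatibility \cite[Theorem 7.2.1]{EGH}. By Proposition~\ref{implies}, $\Pi$ satisfies A1--A3.

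For A4 we make the following hypotheses.
\begin{enumerate}
\item[(TW)] The extension $F/F^+$ is unramified at all finite places, and the unitary group is quasi-split at all finite places. The level $U^p$ is a product of local factors and is hyperspecial at inert places. We have $\zeta_p\notin F$, and $\rbar(G_{F(\zeta_p)})$ is adequate.
\end{enumerate}
Patching \cite[\S2]{CEG}, \cite[Th\'eor\`eme 3.5]{BHS} then gives a power series ring $S_\infty$ over $\cO$, and an $S_\infty$-algebra $R_\infty$ which is a power series ring over the completed tensor product of the local lifting rings. They satisfy
\[\dim R_\infty=\dim S_\infty+[F^+:\Q]\,n(n+1)/2.\]
It also gives an $R_\infty[\prod_vG]$-module $M_\infty$, finite projective over $S_\infty[[\prod_vK]]$, whose quotient by the augmentation ideal of $S_\infty$ is $\tilde S^\vee$. In particular $M_\infty^\vee$ contains $S$, and the two contain the same Serre weights.

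Define $\tilde\Pi$ and $\Pi$ as above, with $M_\infty^\vee$ in place of $\tilde S$. Let $A$ be obtained from $R_\infty$ by imposing at each $v'\ne v$ the crystalline condition given by $V^v$. Axioms A1 and \~A1 are again immediate. By the proofs of Lemmas 4.17 and 4.18 and Theorem 4.19 of \cite{CEG}, $M(V_\lambda)$ is zero or maximal Cohen--Macaulay over the crystalline quotient of $A$ of weights $\lambda+\eta$, and the spherical Hecke algebra acts on it by interpolating $\theta(\rho_y)$. That quotient is reduced and $\cO$-flat, so \~A2 holds. Finally $\Hom_K(\sigma,\Pi)^\vee$ is finite free over $S_\infty/\varpi$, whose dimension is $d$ by the displayed formula. This gives \~A3. So $\Pi$ satisfies A1--A4, for any $m$ such that $\chi_{v,1},\dots,\chi_{v,m}$ are direct summands of $\rhobar_v$.

\subsection{The main theorems for unitary groups}\label{proofs}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
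We work in $S$ for Theorem~\ref{A}, and in $M_\infty^\vee[\varpi]$ for Theorem~\ref{B}. Write $I_v$ for the principal series at $v$ in the definition of ordinarity. Let $\sigma_v^0\subset I_v$ be a weight whose highest weight is strictly dominant. By \cite[Theorem 3.1]{He11}, $I_v$ is the quotient of the compact induction of $\sigma_v^0$ by a maximal ideal $\mathfrak q_v$ of its Hecke algebra.

We change the weight one place at a time. Suppose that for a set $\Delta$ of places above $p$, our space receives a non-zero map from
\[\bigotimes_{v'\in\Delta}\sigma_{v'}\otimes\bigotimes_{v'\notin\Delta}I_{v'},\]
equivariant for $K$ at the places in $\Delta$ and for $G$ at the others. By hypothesis this holds for $\Delta=\varnothing$.

Choose $v\notin\Delta$. Form $\Pi$ as in Subsection~\ref{forms}, using $\sigma_{v'}$ at the places in $\Delta$ and $\sigma^0_{v'}$ at the remaining places $v'\ne v$. Localise it at the ideals $\mathfrak q_{v'}$ for these remaining places. The result is a direct summand of $\Pi$, so it satisfies the same axioms, and it contains $I_v$. In the situation of Theorem~\ref{A}, Lemma~\ref{wall} allows us to put the characters in the given order. By Theorem~\ref{abstract}, the summand contains $\sigma_v$. Taking an embedding of $\sigma_v$ killed by the $\mathfrak q_{v'}$, we obtain the required map for $\Delta\cup\{v\}$. The theorems follow by induction.
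\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $\otimes_v\sigma_v\in W(\rbar)$, with $\sigma_v=F[\lambda+\eta]$. Then $M(V_\lambda)\ne0$, so $\sigma_v\in\Wcr(\rhobar_v)$ by \~A2. By Theorem~\ref{elim}, $\Wcr(\rhobar_v)\subset\Wex(\rhobar_v)$.

Conversely, suppose that $\sigma_v\in\Wex(\rhobar_v)$ for all $v$. In case (i), $\otimes_v\sigma_v$ is modular by Proposition~\ref{four} and Theorem~\ref{B}. In case (ii), it is modular by Proposition~\ref{euler} and Theorem~\ref{A}. So all of these inclusions are equalities.
\end{proof}

\end{document}
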